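\documentclass{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsthm,amssymb,amsmath}
\usepackage[a4paper]{geometry}
\usepackage{enumitem}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[subsection]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{secnumber}[thm]{}
\numberwithin{equation}{section}

\newcommand{\Fq}{\mathbb{F}_q}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Ql}{\overline{\mathbb{Q}}_\ell}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\HH}{\mathrm{H}}
\newcommand{\RR}{\mathrm{R}}
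\newcommand{\geom}{\mathrm{geom}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\Hyp}{Hyp}
\DeclareMathOperator{\Kl}{Kl}
\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Spec}{Spec}

\title{Horizontal Sato--Tate moments of hypergeometric sums\\ over function fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Katz conjectured that the Kloosterman sums $\Kl(a;p)$, with $a$ fixed, follow the Sato--Tate law as the prime $p$ varies. We prove the analogue for $\Fq[T]$ one moment at a time. For each $k$ and each fixed $q$ large in terms of $k$, the $k$-th moment over the primes of degree $d$ tends to the Sato--Tate moment as $d\to\infty$, with a power saving. This is a case of an estimate for confluent hypergeometric sums, valid in every characteristic. The proof rests on a vanishing theorem, in a linear range of degrees, for the cohomology of configuration spaces with wildly ramified coefficients.
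\end{abstract}

\section{Introduction}

This article is concerned with the distribution of confluent hypergeometric sums when the prime modulus varies. Over a given finite field, the Frobenius eigenvalues of these sums are well understood. Their complex absolute values, and their distribution as the argument varies, are known from the works of Deligne and Katz \cite{WeilII,GKM,ESDE}. For characters of order dividing $p-1$, Qin and Xu showed that their $p$-adic valuations are the irregular Hodge numbers of the hypergeometric connection \cite{QX}. Far less is known in the \emph{horizontal} direction, where the argument is fixed and the prime moves.

Let $\psi$ be a non-trivial additive character of $\Fq$. For $x\in\Fq(T)$, let $e(x)$ be the value of $\psi$ at the coefficient of $T^{-1}$ in the expansion of $x$ at infinity. This is the analogue of $\exp(2\pi i x)$. Let $\cP_d$ be the set of monic irreducible polynomials of degree $d$, and put $k_P=\Fq[T]/(P)$ for $P\in\cP_d$. Let $n>m\geq0$, let $N$ divide $q-1$, and let $\chi_1,\dots,\chi_n,\rho_1,\dots,\rho_m$ be characters of $\Fq^\times$ of order dividing $N$, with $\chi_i\neq\rho_j$ for all $i,j$. For $a\in\Fq[T]$ prime to $P$, the \emph{hypergeometric sum modulo $P$} is
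\begin{equation}\label{eq:hyp}
\Hyp(a;P)=\sum_{\substack{x_i,x'_j\in k_P^\times\\ x_1\cdots x_n=a\,x'_1\cdots x'_m}}
e\biggl(\frac{\sum_i x_i-\sum_j x'_j}{P}\biggr)\prod_{i=1}^n\chi_i(\Nm x_i)\prod_{j=1}^m\rho_j^{-1}(\Nm x'_j),
\end{equation}
where $\Nm$ is the norm to $\Fq$. For $m=0$ and trivial characters this is the hyper-Kloosterman sum $\Kl_n(a;P)$, and $\Kl=\Kl_2$ is the Kloosterman sum.

Over $\mathbb{Z}$, Katz conjectured that the angles of $\Kl(a;p)$ are equidistributed for the Sato--Tate measure as $p$ varies \cite[Conj.\,1.2.5]{Katz80}. It is not known that these sums change sign infinitely often. The results of Fouvry--Michel \cite{FM} and Xi \cite{Xi} concern moduli with a bounded number of prime factors.

Over function fields, Cogdell and Piatetski-Shapiro estimated sums of Kloosterman sums over all moduli by automorphic methods \cite{CPS}. Chai--Li \cite{CL} and Fu--Lau--Li--Xi \cite{FLLX} proved Sato--Tate laws at primes for different sums, in which $e(x/P)$ is replaced by $\psi(\Tr_{k_P/\Fq}x)$. Those sums are Frobenius traces of a single sheaf on a curve. In contrast, $e(x/P)=\psi(\Tr_{k_P/\Fq}(x/P'))$, so \eqref{eq:hyp} is a Frobenius trace at a point which depends on the derivative $P'$ of the modulus.

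In this article we treat the sums \eqref{eq:hyp} with $q$ fixed and $d\to\infty$. Let $\cH$ be the hypergeometric sheaf, normalized to have weight zero, and let $G_\geom\subset G\subset\mathrm{GL}_n$ be its geometric and arithmetic monodromy groups. Let $\Theta_P(a)$ be the Frobenius class in $G$ at the point $a/(P')^{n-m}$ of $k_P^\times$. Its trace equals $q^{-d(n+m-1)/2}\Hyp(a;P)$ up to an explicit factor of absolute value one (Lemma~\ref{l:trace}).

\begin{thm}[\S\,\ref{ss:proofs}]\label{t:main}
There is a constant $C>1$, depending only on $n$, $m$ and $N$, with the following property. Let $k\geq1$, and let $V$ be a $G$-subrepresentation of a tensor product of $k$ factors, each the standard representation or its dual. Suppose that the second derived group of $G_\geom$ fixes no non-zero vector of $V$. Then for every non-zero $a\in\Fq[T]$, every $d>\deg a$, and every character $\chi$ of $\Fq^\times$ with $\chi^N=1$, we have
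\[
\biggl|\sum_{P\in\cP_d}\chi(\Nm P')\,\Tr\bigl(\Theta_P(a)\mid V\bigr)\biggr|\leq C^{kd}\,q^{(31d+8)/32}.
\]
\end{thm}

The set $\cP_d$ has about $q^d/d$ elements, so this saves a power as soon as $q>C^{32k}$.

\subsection{Application to the horizontal Sato--Tate conjecture}

Write $\Kl(a;P)=2q^{d/2}\cos\theta_P(a)$ with $\theta_P(a)\in[0,\pi]$. The Sato--Tate law for these angles is equivalent to the convergence of all the moments below.

\begin{thm}[\S\,\ref{ss:proofs}]\label{t:Kl}
There is an absolute constant $C_0$ such that, for $k\geq1$, $q\geq C_0^k$, $a\neq0$ and $d>\deg a$,
\[
\biggl|\frac1{\#\cP_d}\sum_{P\in\cP_d}\bigl(2\cos\theta_P(a)\bigr)^k-\frac2\pi\int_0^\pi(2\cos\theta)^k\sin^2\theta\,\mathrm{d}\theta\biggr|\leq 2d\,q^{\frac14-\frac d{64}}.
\]
\end{thm}

We know of no earlier asymptotic formula of this kind in the literature, even for $k=2$. The corresponding statement holds for all hyper-Kloosterman sums, and more generally whenever $G=G_\geom$ is perfect. If this group is also finite, we obtain the whole equidistribution law for every large fixed $q$ (Corollary~\ref{c:moments}). Theorem~\ref{t:main} also continues the Euler products formed with the classes $\Theta_P(a)$ beyond the line $\operatorname{Re}s=1$ (Corollary~\ref{c:euler}).

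\begin{rem}
(i) For a given $q$, Theorem~\ref{t:Kl} covers the moments of order $k\leq\log q/\log C_0$. It therefore does not prove the full Sato--Tate law for Kloosterman sums over any single field $\Fq(T)$. The restriction comes from Betti numbers: the local system attached to $\Sym^k$ has rank $(k+1)^d$. We prove nothing over $\mathbb{Z}$, and we have not optimized the exponent $31/32$.

(ii) Some hypothesis on $V$ is needed beyond the absence of $G_\geom$-invariants. For example, $\Kl_1(a;P)=e(a/P)$ equals $1$ whenever $d\geq\deg a+2$.
\end{rem}

\subsection{Strategy of proof}

Let $S\subset\A^1$ be a dense open subset, and let $Y_d$ be the space of $d$ distinct ordered points $t_1,\dots,t_d$ of $S$. To a lisse sheaf $\cE$ on $S\times\Gm$ we attach the local system
\[
\cF_d=\bigotimes_{i=1}^d\cE\Bigl(t_i,\frac1{P'(t_i)}\Bigr),\qquad P=\prod_{i=1}^d(T-t_i),
\]
on $Y_d$. The trace formula reduces Theorem~\ref{t:main} to an exponential bound for Betti numbers and to the following statement, which is the main geometric result of the article.

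\begin{thm}[\ref{t:vanishing}]\label{t:vanishing-intro}
Suppose that $\cE$ is tame along $S\times\{0\}$ and that, for infinitely many geometric points $\tau$ of $S$, its restriction to $\{\tau\}\times\Gm$ has no constituent of the form $\cL_\psi(cy)\otimes\cL_\chi(y)$ with $\chi^2=1$. Then $\HH^i(Y_d,\cF_d)=0$ whenever $16i+9\leq d$.
\end{thm}

Linear vanishing ranges on configuration spaces were obtained by Ellenberg--Shusterman \cite{ES} and Ma \cite{Ma} for local systems coming from braided vector spaces, with applications to Gauss sums at primes. These are the closest earlier results, and the case of a Kummer sheaf $\cE$ is of their type. In general $\cF_d$ is wildly ramified along the diagonals, so it is not described by a representation of a braid group. Moreover, each of its factors depends on all $d$ points.

We map $Y_d$ to the projective space of divisors of degree $d$ on $\PP^1$. By the weak Lefschetz theorem, it suffices to show that the local cohomology vanishes in low degrees along one linear subspace. We choose a subspace all of whose divisors contain $\infty$, many triple points, and still more simple points. Near such a divisor, the simple points provide coordinates in which the triple points separate into a product over a one-dimensional base. Each triple point then raises by one the first degree in which there can be nearby cycles.

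The point at infinity is essential. At a triple point of a divisor not containing $\infty$, the numbers $1/P'(t_i)$ are all large, and only the local monodromy of $\cE$ at $y=\infty$ is visible. For the Kloosterman sheaf in odd characteristic, this local monodromy leaves invariants. A root going to infinity multiplies these numbers by a small factor, and the whole monodromy of $\cE$ on $\Gm$ becomes visible.

The detection of primes by representations of $\fS_d$, and the use of Katz's Betti number bounds on spaces of polynomials, follow Sawin \cite{Sawin}. Artin's vanishing theorem was combined with a local study at the boundary, for other sums over $\Fq[T]$, by Sawin and Shusterman \cite{SS}.

\subsection{Organization of this article}

Section~\ref{s:sums} interprets sums to prime moduli on configuration spaces and treats the case of three points. Section~\ref{s:vanishing} proves Theorem~\ref{t:vanishing-intro}. In Section~\ref{s:estimates} we bound the Betti numbers, prove an estimate for general exponential sums (Theorem~\ref{t:general}), and deduce Theorems~\ref{t:main} and~\ref{t:Kl}.

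\section{Hypergeometric sums to prime moduli}\label{s:sums}

Let $p$ be the characteristic of $\Fq$ and let $\Bbbk$ be an algebraic closure of $\Fq$. We fix a prime $\ell\neq p$ and an isomorphism $\Ql\simeq\mathbb{C}$, to which weights refer. Sheaves have coefficients in $\Ql$, and cohomology is taken over $\Bbbk$. We write $\cG(\varphi)$ for the pullback of a sheaf $\cG$ by a map $\varphi$. The Artin--Schreier sheaf is denoted by $\cL_\psi$. The symbol $\cL_\chi$ denotes the rank one sheaf on $\Gm$ attached to a character $\chi$, either of $\Fq^\times$ or of the tame fundamental group of $\mathbb{G}_{m,\Bbbk}$. The order of $\chi$, if finite, is thus prime to $p$.

\subsection{Review of hypergeometric sheaves}

\begin{secnumber}\label{sn:hyp}\textbf{Hypergeometric sheaves.}
Let $\varpi\colon\Gm^{n+m}\to\Gm$ be the map $\prod x_i/\prod x'_j$. By \cite[Thm.\,8.4.2]{ESDE}, the complex
\[
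\RR\varpi_!\Bigl(\cL_\psi\bigl(\textstyle\sum x_i-\sum x'_j\bigr)\otimes\bigotimes_i\cL_{\chi_i}(x_i)\otimes\bigotimes_j\cL_{\rho_j^{-1}}(x'_j)\Bigr)
\]
is a single sheaf, placed in degree $n+m-1$. This sheaf is lisse of rank $n$, geometrically irreducible, tame at $0$, and pure of weight $n+m-1$. Up to a Tate twist, its dual is obtained by inverting $\psi$ and all the $\chi_i$ and $\rho_j$.

Choose an $\ell$-adic unit $\alpha$ with $|\alpha|=q^{(n+m-1)/2}$, and let $\cH$ be the twist of this sheaf by $\alpha^{-\deg}$. The groups $G$ and $G_\geom$ are the Zariski closures of the images of the arithmetic and geometric fundamental groups. They are reductive, since they act irreducibly.

For hyper-Kloosterman sums with $n\geq2$ we take $\alpha=q^{(n-1)/2}$. Then $G=G_\geom$, and this group is $\mathrm{Sp}_n$ for $n$ even, $\mathrm{SL}_n$ for $pn$ odd, $\mathrm{G}_2$ for $(p,n)=(2,7)$, and $\mathrm{SO}_n$ otherwise \cite[11.1, 11.3]{GKM}.
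\end{secnumber}

\begin{lem}\label{l:trace}
Put $\delta=\prod\chi_i/\prod\rho_j$. For $P\in\cP_d$ not dividing $a$, we have
\[
\Hyp(a;P)=(-1)^{n+m-1}\alpha^d\,\delta(\Nm P')\Tr\Theta_P(a).
\]
\end{lem}

\begin{proof}
For a squarefree monic $P$ and a polynomial $x$, the partial fraction expansion shows that
\begin{equation}\label{eq:residue}
\text{the coefficient of $T^{-1}$ in $x/P$ is }\sum_{P(t)=0}\frac{x(t)}{P'(t)}.
\end{equation}
Hence $e(x/P)=\psi(\Tr_{k_P/\Fq}(x/P'))$. Multiply all the variables in \eqref{eq:hyp} by $P'$ and apply the trace formula.
\end{proof}

\subsection{Geometric interpretation}

Let $S\subset\A^1$ be a dense open subset and let $\cE$ be a lisse sheaf on $S\times\Gm$, with coordinates $(T,y)$. On $Y_d=\{(t_1,\dots,t_d)\in S^d\mid t_i\neq t_l\text{ for }i\neq l\}$ we set
\[
y_i=\prod_{l\neq i}(t_i-t_l)^{-1},\qquad \cF_d=\bigotimes_{i=1}^d\cE(t_i,y_i).
\]
The group $\fS_d$ acts freely on $Y_d$. The quotient $X_d$ is the space of squarefree monic polynomials of degree $d$ with roots in $S$. By permuting the factors, $\cF_d$ descends to $X_d$, and we keep the same notation for it. Let $\Lambda^j$ be the $j$-th exterior power of the permutation representation of $\fS_d$, viewed also as a lisse sheaf on $X_d$.

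When $S$ and $\cE$ are defined over $\Fq$ and $P\in\cP_d\cap X_d(\Fq)$, let $t_\cE(P)$ be the Frobenius trace of $\cE$ at the $k_P$-point $(T,1/P')$.

\begin{prop}\label{p:traceformula}
We have
\[
\sum_{P\in\cP_d\cap X_d(\Fq)}t_\cE(P)=\sum_{j=1}^d\sum_i(-1)^{i+j-1}\,\frac jd\,\Tr\bigl(\Frob_q\mid\HH^i_c(X_d,\cF_d\otimes\Lambda^j)\bigr).
\]
\end{prop}

\begin{proof}
If $\sigma\in\fS_d$ has cycles of lengths $d_1,\dots,d_s$, then $\sum_j(-u)^j\Tr(\sigma\mid\Lambda^j)=\prod_i(1-u^{d_i})$. Differentiating at $u=1$ shows that $\sum_j(-1)^{j-1}\frac jd\Tr(\sigma\mid\Lambda^j)$ is the characteristic function of the $d$-cycles. A point $P\in X_d(\Fq)$ is irreducible exactly when Frobenius permutes its roots cyclically. In that case Frobenius permutes the factors of the stalk of $\cF_d$ cyclically. Its trace is then the trace of its $d$-th power on one factor, which is $t_\cE(P)$. The Grothendieck--Lefschetz formula concludes the proof.
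\end{proof}

\begin{defn}
A sheaf on $\mathbb{G}_{m,\Bbbk}$ is \emph{exceptional} if it is isomorphic to $\cL_\psi(cy)\otimes\cL_\chi(y)$ with $c\in\Bbbk$ and $\chi^2=1$. A point $\tau\in S(\Bbbk)$ is \emph{good} if no irreducible constituent of $\cE_\tau=\cE|_{\{\tau\}\times\Gm}$ is exceptional. The sheaf $\cE$ is \emph{admissible} if it is tame along $S\times\{0\}$ and there are infinitely many good points.
\end{defn}

The dual of an admissible sheaf is admissible. Exceptional sheaves have to be excluded from Theorem~\ref{t:vanishing-intro}. Indeed, for $d\geq2$ we have $\sum y_i=0$, and $\prod y_i$ is a square on $Y_{d,\Bbbk}$, so an exceptional sheaf gives a constant $\cF_d$.

\subsection{Configurations of three points}

We work over $\Bbbk$. Let $\Xi$ be the space of three distinct ordered points $\xi_1,\xi_2,\xi_3$ of $\A^1$.

\begin{prop}\label{p:three}
Let $\cG$ be a lisse sheaf on $\Gm$ without exceptional constituents. Let $\kappa\in\Bbbk^\times$ and put $\eta_i=\kappa\prod_{l\neq i}(\xi_i-\xi_l)^{-1}$. Then
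\[
\HH^0\bigl(\Xi,\cG(\eta_1)\otimes\cG(\eta_2)\otimes\cG(\eta_3)\bigr)=0.
\]
\end{prop}

\begin{proof}
Let $H\subset\Gm^3$ be the surface where the sum of the coordinates vanishes. The functions $\xi_1$ and $(w_1,w_2,w_3)=(\xi_2-\xi_3,\xi_3-\xi_1,\xi_1-\xi_2)$ identify $\Xi$ with $\A^1\times H$. We have $\eta_i=sw_i$ with $s=-\kappa/(w_1w_2w_3)$. Hence $w\mapsto(\eta,s)$ identifies the factor $H$ with the cover $\kappa s^2=-\eta_1\eta_2\eta_3$ of $H$. This cover is \'etale of degree two for $p$ odd, and radicial for $p=2$.

Suppose the group in the statement is non-zero. Pushing forward to $H$ and passing to graded pieces, we find a character $\chi$ with $\chi^2=1$ and irreducible constituents $\cG_1,\cG_2,\cG_3$ of $\cG\otimes\cL_\chi$ such that $\HH^0(H,\bigotimes_i\cG_i(\eta_i))\neq0$.

Any two of the $\eta_i$ identify $H$ with an open subset of $\Gm^2$. Thus $\pi_1(H)$ maps onto the product of the two copies of $\pi_1(\Gm)$, and the sheaves $\cG_1(\eta_1)\otimes\cG_2(\eta_2)$ and $\cG_3(\eta_3)$ are irreducible. It follows that
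\begin{equation}\label{eq:three}
\cG_1(\eta_1)\otimes\cG_2(\eta_2)\simeq\cG_3^\vee(-\eta_1-\eta_2).
\end{equation}
By symmetry, each of the three ranks is the product of the other two, so all are equal to one. The left side of \eqref{eq:three} is lisse on $\Gm^2$, so $\cG_3$ is lisse at $0$, and likewise for $\cG_1$ and $\cG_2$. Thus \eqref{eq:three} extends to $\A^2$. Restricting it to the two axes, we see that $\cL=\cG_1$ satisfies
\[
\cL(\eta_1+\eta_2)\simeq\cL(\eta_1)\otimes\cL(\eta_2).
\]

The Fourier transform of $\cL$ is non-zero. So some twist $\cL'=\cL\otimes\cL_\psi(-cy)$, with $c\in\Bbbk$, has $\RR\Gamma_c(\A^1,\cL')\neq0$. The sheaf $\cL'$ satisfies the same identity as $\cL$. Integrating this identity over $\eta_1$ shows that $\RR\Gamma_c(\A^1,\cL')\otimes\cL'$ is constant. Hence $\cL'$ is constant, and $\cL_\psi(cy)\otimes\cL_\chi$ is a constituent of $\cG$. This is a contradiction.
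\end{proof}

\section{Cohomology of configuration spaces}\label{s:vanishing}

In this section we work over $\Bbbk$ and prove the vanishing theorem (Theorem~\ref{t:vanishing}).

\subsection{Nearby cycles and the weak Lefschetz theorem}

\begin{secnumber}\label{sn:nearby}\textbf{Nearby cycles.}
Let $R$ be the henselization of $\Bbbk[\lambda]$ at $0$, with fraction field $K$. Let $\overline R$ be its integral closure in an algebraic closure $\overline K$. For a scheme $W$ of finite type over $R$ and a closed point $w$ of its special fiber, the \emph{Milnor fiber} is $W^w=(W\otimes_R\overline R)_{(w)}\otimes_{\overline R}\overline K$. Here the subscript $(w)$ denotes the strict henselization. For a constructible complex $L$ on $W_K$, the nearby cycles have stalk $(\RR\Psi L)_w=\RR\Gamma(W^w,L)$. We use three facts.
\begin{enumerate}[label=(\alph*)]
\item If $(\RR\Psi L)_w$ is concentrated in degrees $\geq\nu$, then so is $\RR\Gamma(W_{(w)}\otimes_RK,L)$. This follows from the Hochschild--Serre spectral sequence.
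\item Let $W=W_0\times_R\dots\times_RW_\nu$ and $w=(w_s)$. Let $\iota_s\colon U_s\to W_{s,K}$ be open immersions with product $\iota$, and let $\cG_s$ be a lisse sheaf on $U_s$. Then
\[
\bigl(\RR\Psi\,\RR\iota_*(\cG_0\boxtimes\dots\boxtimes\cG_\nu)\bigr)_w\simeq\bigotimes_{s=0}^\nu(\RR\Psi\,\RR\iota_{s*}\cG_s)_{w_s}.
\]
This combines the K\"unneth formula for direct images over a field \cite[4.2.7]{BBD} with Gabber's K\"unneth formula for nearby cycles \cite[Thm.\,4.7]{Illusie}. Neither requires tameness.
\item Suppose $W$ is smooth over $R$. Then $W^w$ is a non-empty open subset of the spectrum of a normal local ring, hence is irreducible. Moreover, the nearby cycles of a sheaf which is lisse on all of $W$ are its restriction to the special fiber.
\end{enumerate}
\end{secnumber}

\begin{lem}\label{l:lefschetz}
Let $Y$ be a smooth variety of dimension $d$, let $j\colon Y\to\PP^d$ be quasi-finite, and let $\cF$ be lisse on $Y$. Let $Z\subset\PP^d$ be a linear subspace of dimension $r$. If $(\RR^ij_*\cF)|_Z=0$ for all $i\leq r$, then $\HH^i(Y,\cF)=0$ for all $i\leq r$.
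\end{lem}

\begin{proof}
Let $L$ be a complex in ${}^p\mathrm{D}^{\geq b}(\PP^b)$ for the middle perversity, and let $H$ be a hyperplane. Since the complement of $H$ is affine, Artin's theorem gives $\HH^i_c(\PP^b\setminus H,L)=0$ for $i<b$, and $L|_H$ lies in ${}^p\mathrm{D}^{\geq b-1}(H)$ \cite[4.1.2, 4.1.10]{BBD}. In particular $\HH^i(\PP^b,L)\to\HH^i(H,L)$ is injective for $i\leq b-1$.

As $j$ is quasi-finite, $\RR j_*\cF$ lies in ${}^p\mathrm{D}^{\geq d}(\PP^d)$. Applying the above along a flag from $\PP^d$ down to $Z$, we find that $\HH^i(Y,\cF)$ injects into $\HH^i(Z,\RR j_*\cF)$ for $i\leq r$. The latter group vanishes by hypothesis.
\end{proof}

\subsection{A linear space of divisors}

We identify $\PP^d$ with the space of effective divisors of degree $d$ on $\PP^1$.

\begin{lem}\label{l:linear}
Let $r\geq0$ and $d\geq16r+9$, and let $\tau_1,\dots,\tau_{2r+1}$ be distinct points of $S$. There is a linear subspace $Z\subset\PP^d$ of dimension $r$ such that every divisor $D\in Z(\Bbbk)$ has the following properties:
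\begin{enumerate}[label=(\arabic*)]
\item $D$ contains $\infty$;
\item at least $r+1$ of the points $\tau_s$ have multiplicity exactly $3$ in $D$;
\item more than $d/2$ points of $S$ have multiplicity exactly $1$ in $D$.
\end{enumerate}
\end{lem}

\begin{proof}
Put $D_0=[\infty]+3\sum_s[\tau_s]$ and $b=d-6r-4$. The map $D'\mapsto D_0+D'$ embeds $\PP^b$ linearly in $\PP^d$. Let $S'=S\setminus\{\tau_1,\dots,\tau_{2r+1}\}$.

The divisors $D'$ containing at least $r+1$ of the $\tau_s$ form a subset of codimension $r+1$ in $\PP^b$. Next, suppose that $D'$ has exactly $b-u$ simple points in $S'$. The rest of $D'$ has degree $u$ and consists of multiple points and of points of the finite set $\PP^1\setminus S'$. It therefore depends on at most $u/2$ parameters. So the divisors with $u\geq2r+1$ form a constructible subset of codimension at least $r+1$.

A general linear subspace $Z'\subset\PP^b$ of dimension $r$ misses both subsets. Take $Z=D_0+Z'$. Properties (1) and (2) are clear. Each $D\in Z$ has at least $b-2r=d-8r-4>d/2$ simple points in $S$.
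\end{proof}

\subsection{Calculation of the local cohomology}

\begin{thm}\label{t:vanishing}
If $\cE$ is admissible, then $\HH^i(Y_d,\cF_d)=0$ whenever $16i+9\leq d$.
\end{thm}

The theorem follows from a local statement about the open immersion $\tilde\jmath\colon Y_d\to(\PP^1)^d$.

\begin{prop}\label{p:local}
Suppose $\cE$ is tame along $S\times\{0\}$. Let $z=(z_1,\dots,z_d)$ be a closed point of $(\PP^1)^d$, and put $D=\sum[z_i]$. Assume that $D$ contains $\infty$, that $\nu$ distinct good points $\tau_1,\dots,\tau_\nu$ have multiplicity exactly $3$ in $D$, and that $D$ has more than $d/2$ simple points in $S$. Then $(\RR^i\tilde\jmath_*\cF_d)_z=0$ for $i<\nu$.
\end{prop}

\begin{proof}
For $1\leq s\leq\nu$, let $A_s$ be the set of the three indices $i$ with $z_i=\tau_s$. Let $B$ be the set of indices of the simple points of $D$ in $S$, and let $A_0$ consist of the remaining indices.

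\medskip\noindent\textbf{Step 1: coordinates.}
Choose $t_0\in\Bbbk$ outside the support of $D$, and write $t_i=t_0+1/x_i$. The $x_i$ identify a neighborhood of $z$ with $\A^d$, and $t_i=\infty$ corresponds to $x_i=0$. Put
\[
f(X)=\prod_{i=1}^d(X-x_i),\qquad\lambda=-f(0).
\]
The function $\lambda$ vanishes at $z$, because $D$ contains $\infty$. From $t_i-t_l=(x_l-x_i)/(x_ix_l)$ we get
\begin{equation}\label{eq:y}
y_i=\lambda\,x_i^{d-2}/f'(x_i).
\end{equation}

For $0\leq s\leq\nu$, let $f_s=\prod_{i\in A_s}(X-x_i)$. Put $g_0=Xf_0$, and $g_s=f_s$ for $s\geq1$. Let $M_s$ be the affine space whose coordinates are the $x_i$ for $i\in A_s$, together with the coefficients of a polynomial $v_s(X)$ of degree $<\deg g_s$. We define
\[
\Phi\colon\A^d\longrightarrow M=M_0\times\dots\times M_\nu
\]
by keeping the $x_i$ with $i\notin B$ and taking for $v_s$ the remainder of $f/f_s$ modulo $g_s$. Write $\Phi(z)=w=(w_s)$. Then
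\begin{equation}\label{eq:ys}
\lambda=-f_0(0)v_0(0),\qquad y_i=\frac{\lambda\,x_i^{d-2}}{f_s'(x_i)\,v_s(x_i)}\quad(i\in A_s).
\end{equation}
In particular $\lambda$ is a function on $M_0$.

Let $U_s\subset M_s$ be the open subset where the $x_i$ are distinct and non-zero, the $t_i$ lie in $S$, and the $v_s(x_i)$ are non-zero. For $s=0$ we also require $v_0(0)\neq0$, so that $\lambda$ is invertible on $U_0$. Let $\iota\colon U=\prod U_s\to M$ be the inclusion. In a neighborhood of $z$ we have $Y_d=\Phi^{-1}(U)$. The formulas \eqref{eq:ys} define lisse sheaves
\[
\cG_s=\bigotimes_{i\in A_s}\cE(t_i,y_i).
\]
Here $\cG_0$ lives on $U_0$. For $s\geq1$, the sheaf $\cG_s$ lives on $U_s\times\Gm$, where $\lambda$ is the coordinate on $\Gm$. We need two lemmas, which are proved below.

\begin{lem}\label{l:smooth}
The morphism $\Phi$ is smooth at $z$.
\end{lem}

\begin{lem}\label{l:triple}
For $s\geq1$, let $W_s=M_s\times\Spec R$ and let $\iota_s\colon U_{s,K}\to W_{s,K}$ be the inclusion. Then $(\RR\Psi\,\RR\iota_{s*}\cG_s)_{w_s}$ is concentrated in degrees $\geq1$.
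\end{lem}

\noindent\textbf{Step 2: removing the simple points.}
Let $\Omega$ be the strict henselization of $\A^d$ at $z$, and let $\Omega^\circ$ be the inverse image of $Y_d$ in $\Omega$. The stalk we have to study is $\RR\Gamma(\Omega^\circ,\cF_d)$.

Let $l\in B$. By \eqref{eq:y}, $y_l$ is the product of $\lambda$ and a unit on $\Omega$. So $(t_l,y_l)$ maps $\Omega$ to the strict henselization of $S\times\A^1$ at $(z_l,0)$. By Abhyankar's lemma, the complement of $y=0$ in the latter scheme has the same tame fundamental group as $\Gm$ \cite[XIII, 5.3]{SGA1}. This group is abelian, so $\cE$ is there a successive extension of sheaves $\cL_\chi(y)$. The pullback of $\cL_\chi$ by a unit of $\Omega$ is constant. Thus $\cE(t_l,y_l)$ is a successive extension of sheaves $\cL_\chi(\lambda)$ on $\Omega^\circ$.

It follows that $\cF_d|_{\Omega^\circ}$ is a successive extension of sheaves $\Phi^*\cG_\chi$, where
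\[
\cG_\chi=\bigl(\cL_\chi(\lambda)\otimes\cG_0\bigr)\otimes\cG_1\otimes\dots\otimes\cG_\nu
\]
is a sheaf on $U$. By Lemma~\ref{l:smooth} and smooth base change, $\RR\Gamma(\Omega^\circ,\Phi^*\cG_\chi)=(\RR\iota_*\cG_\chi)_w$. It remains to show that this complex is concentrated in degrees $\geq\nu$.

\medskip\noindent\textbf{Step 3: the K\"unneth formula.}
Let $W_0$ and $W$ be the base changes to $R$ of $\lambda\colon M_0\to\A^1$ and $\lambda\colon M\to\A^1$. Then $W=W_0\times_R W_1\times_R\dots\times_RW_\nu$. Over $K$, the sheaf $\cG_\chi$ is the external product of its $\nu+1$ displayed factors. By \ref{sn:nearby}(b), the complex $(\RR\Psi\,\RR\iota_*\cG_\chi)_w$ is a tensor product of $\nu+1$ complexes. The first is concentrated in degrees $\geq0$, and the others in degrees $\geq1$ by Lemma~\ref{l:triple}. So the product is concentrated in degrees $\geq\nu$.

Since $\lambda$ is invertible on $U$, we have $(\RR\iota_*\cG_\chi)_w=\RR\Gamma(W_{(w)}\otimes_RK,\RR\iota_*\cG_\chi)$. We conclude by \ref{sn:nearby}(a).
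\end{proof}

\begin{proof}[Proof of Lemma~\ref{l:smooth}]
It suffices to show that, at $z$, the differential of $(v_0,\dots,v_\nu)$ with respect to the variables $x_l$, $l\in B$, is surjective. Put $f_B=\prod_{l\in B}(X-x_l)$. The derivative of $v_s$ along $\sum_{l\in B}c_l\,\partial/\partial x_l$ is the class of
\[
-h\prod_{s'\neq s}f_{s'}\pmod{g_s},\qquad\text{where }h=\sum_{l\in B}c_l\,\frac{f_B}{X-x_l}.
\]
At $z$ the roots of $f_B$ are distinct, so $h$ runs through all polynomials of degree $<\#B$. Also at $z$, the polynomials $g_0$ and $f_0$ have the same roots, since $f_0(0)=0$. Hence the $g_s$ are pairwise coprime, and $\prod_{s'\neq s}f_{s'}$ is invertible modulo $g_s$. Finally,
\[
\sum_s\deg g_s=d-\#B+1\leq\#B.
\]
The Chinese remainder theorem now gives the surjectivity.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{l:triple}]
Number the elements of $A_s$ as $1,2,3$, and write $w_s=(x^*,x^*,x^*,v^*)$. Both $x^*$ and $v^*(x^*)$ are non-zero. The cohomology in degree $0$ of the complex in question is the space $\Gamma$ of sections of $\cG_s$ over the inverse image $\Sigma$ of $U_s$ in the Milnor fiber $W_s^{w_s}$. The scheme $\Sigma$ is connected by \ref{sn:nearby}(c). We must show that $\Gamma=0$.

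Choose $\varepsilon\in\overline R$ with $\varepsilon^2=\lambda$, and consider the $\overline R$-morphism
\[
\gamma\colon\Xi\times\Spec\overline R\longrightarrow M_s\times\Spec\overline R,\qquad x_i=x^*+\varepsilon\xi_i,\quad v_s=v^*.
\]
It contracts the special fiber $\Xi$ to $w_s$. We have $f_s'(x_i)=\varepsilon^2\prod_{l\neq i}(\xi_i-\xi_l)$. So the factor $\lambda$ cancels in \eqref{eq:ys}, and
\[
\gamma^*y_i=\frac{x_i^{d-2}}{v^*(x_i)\prod_{l\neq i}(\xi_i-\xi_l)}.
\]
Restrict $\gamma$ to the open neighborhood of the special fiber on which the $x_i$ and $v^*(x_i)$ are invertible and the $t_i$ lie in $S$. There $(t_i,y_i)$ is a morphism to $S\times\Gm$, and the generic fiber maps to $U_s$. Therefore $\gamma^*\cG_s$ extends to a lisse sheaf on this neighborhood. By \ref{sn:nearby}(c), its nearby cycles are
\[
\cG=\bigotimes_{i=1}^3\cE_{\tau_s}\Bigl(\kappa\prod_{l\neq i}(\xi_i-\xi_l)^{-1}\Bigr),\qquad\kappa=\frac{(x^*)^{d-2}}{v^*(x^*)}.
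\]

The functoriality of nearby cycles gives a morphism from the constant sheaf with value $\Gamma$ on $\Xi$ to $\cG$. Its stalk at a closed point $\xi$ is the pullback of sections of $\cG_s$ from $\Sigma$ to the Milnor fiber at $\xi$. This pullback is injective, because $\cG_s$ is lisse, $\Sigma$ is connected, and that Milnor fiber is non-empty. Hence $\Gamma$ embeds in $\HH^0(\Xi,\cG)$. Since $\tau_s$ is good, this group vanishes by Proposition~\ref{p:three}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:vanishing}]
Let $r\geq0$ satisfy $16r+9\leq d$. Choose $2r+1$ good points, and let $Z$ be given by Lemma~\ref{l:linear}. Let $j\colon Y_d\to\PP^d$ be the composition of $\tilde\jmath$ with the finite morphism $(\PP^1)^d\to\PP^d$. The stalk of $\RR^ij_*\cF_d$ at $D\in Z(\Bbbk)$ is the direct sum of the stalks of $\RR^i\tilde\jmath_*\cF_d$ at the points above $D$. These vanish for $i\leq r$, by Proposition~\ref{p:local} with $\nu=r+1$. The theorem follows from Lemma~\ref{l:lefschetz}.
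\end{proof}

\section{Betti numbers and estimates for sums over primes}\label{s:estimates}

The estimate of this section applies to any admissible sheaf that arises from exponential sums. We measure the complexity of such a sheaf as follows.

\begin{defn}\label{d:presentation}
A \emph{presentation of $\cE$ of size $c$ and height $h$} is a closed subscheme $W$ of $\Spec\Bbbk[T,u_1,\dots,u_c]$, with $c\geq2$, such that:
\begin{enumerate}[label=(\arabic*)]
\item $W$ is defined by at most $c$ polynomials, of degree $\leq2$ in $u$ and of degree $\leq h$ in $T$;
\item $\pi=(T,u_1)$ maps $W$ into $S\times\Gm$;
\item over $\Bbbk$, a shift of $\cE$ is a direct summand of $\RR\pi_!\cL_\psi(u_1u_2)$.
\end{enumerate}
\end{defn}

Equations of higher degree are brought to this form by introducing one new variable for each multiplication.

\begin{thm}\label{t:general}
Let $\cE$ be a lisse sheaf on $S\times\Gm$ over $\Fq$ which is admissible, is pure of weight $0$, and has a presentation of size $c$ and height $h$. Then for $d\geq\max(h,1)$,
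\[
\biggl|\sum_{P\in\cP_d\cap X_d(\Fq)}t_\cE(P)\biggr|\leq4^{(6c+14)d}\,q^{(31d+8)/32}.
\]
\end{thm}

\subsection{Sums of Betti numbers}

\begin{thm}[{\cite[Thm.\,12]{KatzBetti}}]\label{t:Katz}
Let $X\subset\A^b_\Bbbk$ be defined by $r$ polynomials of degree $\leq2$, and let $\varphi$ be a polynomial of degree $\leq2$. Then $\sum_i\dim\HH^i_c(X,\cL_\psi(\varphi))\leq3\cdot4^{b+r}$.
\end{thm}

\begin{prop}\label{p:betti}
If $\cE$ has a presentation of size $c$ and height $h\leq d$, then
\[
\sum_{j=0}^d\sum_i\dim\HH^i_c(X_d,\cF_d\otimes\Lambda^j)\leq4^{(6c+14)d}.
\]
\end{prop}

\begin{proof}
Replace $W$ by $W'=W\times\Gm$, which is defined in $c+2$ variables by at most $c+1$ polynomials $Q_s(T,u)$. The compactly supported cohomology of $\Gm$ consists of a line in degree $1$ and a line in degree $2$. So the direct image with compact supports of $\cL_\psi(u_1u_2)$ from $W'$ to $S\times\Gm$ has a direct summand $\cE\otimes E$. Here $E$ is a graded vector space made of two lines in consecutive degrees.

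Embed $Y_d$ in $(S\times\Gm)^d$ by the functions $(t_i,y_i)$, and let $\mathcal Y$ be its inverse image in $(W')^d$. The group $\fS_d$ acts freely on $\mathcal Y$. Let $\mathcal X$ be the quotient, and let $\varphi$ be the function on $\mathcal X$ obtained by summing $u_1u_2$ over the $d$ factors. By the K\"unneth formula, $\HH^*_c(\mathcal Y,\cL_\psi(\varphi))$ has $\HH^*_c(Y_d,\cF_d)\otimes E^{\otimes d}$ as an $\fS_d$-equivariant direct summand. The action on $E^{\otimes d}$ follows the Koszul sign rule, so its graded pieces are the representations
\[
\mathrm{Ind}_{\fS_j\times\fS_{d-j}}^{\fS_d}(\mathrm{sgn}\boxtimes1)=\Lambda^j,\qquad0\leq j\leq d.
\]
Taking invariants, we see that the sum in the statement is at most $\dim\HH^*_c(\mathcal X,\cL_\psi(\varphi))$.

By Lagrange interpolation, $\mathcal X$ is the space of tuples $(P,u_1(T),\dots,u_{c+2}(T))$, with $P$ monic of degree $d$ and $\deg u_i<d$, such that
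\[
P\mid u_1P'-1\qquad\text{and}\qquad P\mid Q_s(T,u(T))\quad\text{for all }s.
\]
Indeed, the first condition forces $P$ to be squarefree, and the others force its roots to lie in $S$. By \eqref{eq:residue}, $\varphi$ is the coefficient of $T^{d-1}$ in $u_2$, which is a linear function.

There are at most $c+2$ divisibility conditions. For each of them we introduce the quotient, a polynomial of degree $<2d$, as a new unknown. The condition then becomes at most $3d$ equations of degree $\leq2$ in the coefficients. Thus $\mathcal X$ is defined in at most $(3c+7)d$ variables by at most $(3c+6)d$ such equations. Theorem~\ref{t:Katz} gives the bound $3\cdot4^{(6c+13)d}$.
\end{proof}

\subsection{Sums over primes: proof of Theorem~\ref{t:general}}

By Poincar\'e duality, $\HH^{2d-i}_c(X_d,\cF_d\otimes\Lambda^j)$ is dual to the space of $\fS_d$-invariants in $\HH^i(Y_d,\cF_d^\vee)\otimes\Lambda^j$. Theorem~\ref{t:vanishing}, applied to $\cE^\vee$, shows that it vanishes unless $i\geq(d-8)/16$. The sheaf $\cF_d\otimes\Lambda^j$ is pure of weight $0$. By Deligne's theorem \cite[3.3.1, 3.3.10]{WeilII}, the Frobenius eigenvalues on the non-zero groups therefore have absolute value at most
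\[
q^{d-i/2}\leq q^{(31d+8)/32}.
\]
The theorem follows from Propositions~\ref{p:traceformula} and~\ref{p:betti}. \qed

\subsection{Hypergeometric sums: proofs of Theorems~\ref{t:main} and~\ref{t:Kl}}\label{ss:proofs}

\begin{proof}[Proof of Theorem~\ref{t:main}]
Let $\cH_V$ be the lisse sheaf on $\Gm$ attached to $V$. On $S\times\Gm$, with $S=\{a\neq0\}$, put
\[
\cE=\cL_{\chi^{-1}}(y)\otimes\cH_V\bigl(a(T)\,y^{n-m}\bigr).
\]
This sheaf is pure of weight $0$ and tame along $y=0$. As $d>\deg a$, every $P\in\cP_d$ lies in $X_d(\Fq)$, and $t_\cE(P)=\chi(\Nm P')\Tr(\Theta_P(a)\mid V)$.

Let $\tau\in S(\Bbbk)$. The geometric monodromy group $G'$ of $\cH(a(\tau)y^{n-m})$ is normal in $G_\geom$, with finite cyclic quotient. So $G'$ is reductive and contains the derived group of $G_\geom$. A constituent of rank one of $\cE_\tau$ would give a $G'$-stable line in $V$. This line would be fixed by the derived group of $G'$, and hence by the second derived group of $G_\geom$, contrary to the hypothesis. Thus every $\tau$ is good, and $\cE$ is admissible.

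To construct a presentation, we absorb the multiplicative characters into Kummer covers, as in \cite[\S\,2.3]{QX}. Consider the scheme over $S\times\Gm$ with invertible coordinates $s,x_i,x'_j$ and equations
\[
s^N=y,\qquad\prod_ix_i^N=a(T)\prod_j(x'_j)^N.
\]
Put $u_1=y$ and $u_2=\sum_ix_i^N-\sum_j(x'_j)^N$. We decompose $\RR\pi_!\cL_\psi(u_1u_2)$ under the action of the $N$-th roots of unity on $s,x_i,x'_j$, and rescale the $N$-th powers of the $x_i$ and $x'_j$ by $y$. By \ref{sn:hyp}, this shows that a shift of $\cL_{\chi'}(y)\otimes\cH(a(T)y^{n-m})$ is a direct summand over $\Bbbk$, for every $\chi'$ of order dividing $N$. Changing the sign of $u_2$ gives the same for $\cH^\vee$.

Now take the fiber product over $S\times\Gm$ of $k$ such schemes, and add their functions $u_2$. Since $G_\geom$ is reductive, $\cH_V$ is geometrically a direct summand of the given tensor product. So the K\"unneth formula yields condition (3) of Definition~\ref{d:presentation}. After introducing variables for $u_2$, for the inverses (including that of $a$) and for the partial products, we obtain a presentation of $\cE$ of height $\deg a$ and of size at most $c_0k$, where $c_0$ depends only on $n$, $m$ and $N$. Theorem~\ref{t:general} gives the result with $C=4^{6c_0+14}$.
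\end{proof}

\begin{cor}\label{c:moments}
Suppose that $G=G_\geom$ and that this group is perfect, as is the case for $\Kl_n$ with $n\geq2$. Let $G_c$ be a maximal compact subgroup of $G(\mathbb C)$, with Haar probability measure $\mathrm{d}g$. Let $a\neq0$.
\begin{enumerate}[label=(\arabic*)]
\item Let $i,j\geq0$ and $k=i+j\geq1$. If $q\geq C^{64k}$ and $d>\deg a$, then
\[
\biggl|\frac1{\#\cP_d}\sum_{P\in\cP_d}\bigl(\Tr\Theta_P(a)\bigr)^i\bigl(\overline{\Tr\Theta_P(a)}\bigr)^j-\int_{G_c}(\Tr g)^i(\overline{\Tr g})^j\,\mathrm{d}g\biggr|\leq2d\,q^{\frac14-\frac d{64}}.
\]
\item If $G$ is finite and $q\geq C^{64\,\#G}$, then the classes $\Theta_P(a)$, for $P\in\cP_d$, become equidistributed in $G$ as $d\to\infty$.
\end{enumerate}
\end{cor}

\begin{proof}
(1) Consider the tensor product of $i$ copies of the standard representation and $j$ copies of its dual. By purity, the summand is the trace of $\Theta_P(a)$ on it. Write this representation as the direct sum of its invariants and a complement $V$. The integral is the dimension of the invariants. Since $G$ is perfect, Theorem~\ref{t:main} applies to $V$. It remains to use $C^{kd}\leq q^{d/64}$ and $\#\cP_d\geq q^d/(2d)$.

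(2) By the Burnside--Brauer theorem, every non-trivial irreducible representation of $G$ occurs in the $k$-th tensor power of the standard one for some $1\leq k<\#G$. By Theorem~\ref{t:main}, the mean of its character over the classes $\Theta_P(a)$ tends to $0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:Kl}]
Take $(n,m,N)=(2,0,1)$. Then $G_c=\mathrm{SU}(2)$, and $\Tr\Theta_P(a)=-2\cos\theta_P(a)$ by Lemma~\ref{l:trace}. The trace on $\mathrm{SU}(2)$ is distributed as $2\cos\theta$ for the measure $\frac2\pi\sin^2\theta\,\mathrm{d}\theta$, and this distribution is symmetric about $0$. So the theorem is Corollary~\ref{c:moments}(1), with $C_0=C^{64}$.
\end{proof}

\begin{cor}\label{c:euler}
Let $V$ and $a$ be as in Theorem~\ref{t:main}. The Euler product
\[
\prod_{P\nmid a}\det\bigl(1-q^{-s\deg P}\,\Theta_P(a)\mid V\bigr)^{-1},\qquad\operatorname{Re}s>1,
\]
extends to a holomorphic function without zeros on $\operatorname{Re}s>\frac{31}{32}+\frac{k\log C}{\log q}$.
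\end{cor}

\begin{proof}
Expand the logarithm of the product. The eigenvalues of $\Theta_P(a)$ have absolute value one, so the terms coming from proper prime powers converge absolutely for $\operatorname{Re}s>1/2$. The remaining series is $\sum_dq^{-ds}\sum_{P\in\cP_d,\,P\nmid a}\Tr(\Theta_P(a)\mid V)$. By Theorem~\ref{t:main}, it converges locally uniformly in the stated half-plane.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BBD} A.~Beilinson, J.~Bernstein and P.~Deligne. Faisceaux pervers. \emph{Ast\'erisque} 100, 1982.

\bibitem{CL} C.-L.~Chai and W.-C.~W.~Li. Character sums, automorphic forms, equidistribution, and Ramanujan graphs.~I. The Kloosterman sum conjecture over function fields. \emph{Forum Math.} 15, 2003.

\bibitem{CPS} J.~W.~Cogdell and I.~Piatetski-Shapiro. \emph{The arithmetic and spectral analysis of Poincar\'e series}. Academic Press, 1990.

\bibitem{WeilII} P.~Deligne. La conjecture de Weil.~II. \emph{Publ. Math. IH\'ES} 52, 1980.

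\bibitem{ES} J.~Ellenberg and M.~Shusterman. Averages of arithmetic functions over conductors of function fields. arXiv:2601.01242.

\bibitem{FM} \'E.~Fouvry and Ph.~Michel. Sur le changement de signe des sommes de Kloosterman. \emph{Ann. of Math.} 165, 2007.

\bibitem{FLLX} L.~Fu, Y.-K.~Lau, W.-C.~W.~Li and P.~Xi. Equidistribution of Kloosterman sums over function fields. \emph{Int. Math. Res. Not.} 2025, no.~15, rnaf229.

\bibitem{SGA1} A.~Grothendieck. \emph{Rev\^etements \'etales et groupe fondamental (SGA~1)}. Lecture Notes in Math. 224, Springer, 1971.

\bibitem{Illusie} L.~Illusie. Autour du th\'eor\`eme de monodromie locale. \emph{Ast\'erisque} 223, 1994.

\bibitem{Katz80} N.~M.~Katz. Sommes exponentielles. \emph{Ast\'erisque} 79, 1980.

\bibitem{GKM} N.~M.~Katz. \emph{Gauss sums, Kloosterman sums, and monodromy groups}. Ann. of Math. Studies 116, 1988.

\bibitem{ESDE} N.~M.~Katz. \emph{Exponential sums and differential equations}. Ann. of Math. Studies 124, 1990.

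\bibitem{KatzBetti} N.~M.~Katz. Sums of Betti numbers in arbitrary characteristic. \emph{Finite Fields Appl.} 7, 2001.

\bibitem{Ma} Z.~Y.~Ma. Optimal homological vanishing: cancellation of character sums and Patterson's conjecture over $\mathbb{F}_q[t]$. arXiv:2606.26440.

\bibitem{QX} Y.~Qin and D.~Xu. Irregular Hodge filtration of hypergeometric differential equations. arXiv preprint, 2023.

\bibitem{Sawin} W.~Sawin. Square-root cancellation for sums of factorization functions over short intervals in function fields. \emph{Duke Math. J.} 170, 2021.

\bibitem{SS} W.~Sawin and M.~Shusterman. M\"obius cancellation on polynomial sequences and the quadratic Bateman--Horn conjecture over function fields. \emph{Invent. Math.} 229, 2022.

\bibitem{Xi} P.~Xi. When Kloosterman sums meet Hecke eigenvalues. \emph{Invent. Math.} 220, 2020.

\end{thebibliography}

\end{document}
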